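\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\VF}{\mathrm{VF}}
\newcommand{\Lie}{\mathrm{Lie}(X)}
\newcommand{\Liealg}{\mathrm{Lie}_{alg}(X)}
\newcommand{\Aut}{\mathrm{Aut}_{hol}(X)}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{thm}{Theorem}

\title{A Characterization of the Density Property of Stein Manifolds}
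\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for a Stein manifold to have the density property, and use it to remove the tree from the criterion based on compatible tuples. It follows that smooth flexible affine surfaces have the algebraic density property, as do smooth flexible affine varieties with a faithful action of a reductive group of dimension at least two. Flexibility alone is not enough: we construct a smooth flexible affine fourfold without the algebraic density property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Lie$ be the Lie algebra generated by the $\C$-complete holomorphic vector fields on a Stein manifold $X$. Following Varolin \cite{Var}, $X$ has the \textit{density property} if $\Lie$ is dense in the space of all holomorphic vector fields. An affine algebraic manifold has the \textit{algebraic density property} if the Lie algebra $\Liealg$ generated by its complete algebraic vector fields contains every algebraic vector field. These properties are the basis of Anders\'en--Lempert theory, which is surveyed in \cite{FK}. Throughout, $X$ is connected of dimension $n\geq 2$, and subalgebras of functions contain the constants.

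The standard way to verify the density property is through the compatible pairs of Kaliman and Kutzschebauch \cite{KK}. Andrist, Freudenburg, Huang, Kutzschebauch and Schott \cite{AFHKS} extended this method. They call complete vector fields $\theta_1,\dots,\theta_m$ compatible if
\begin{enumerate}[label=(\Roman*)]
\item the closure of $\mathrm{span}(\prod_i\ker\theta_i)$ contains a non-zero ideal of $\OO(X)$, and
\item the $\theta_i$ are the vertices of a tree directed towards the root $\theta_1$, in which each edge $\theta_i\to\theta_j$ carries a function from $(\ker\theta_i^2\setminus\ker\theta_i)\cap\ker\theta_j$.
\end{enumerate}
Their main theorem gives the density property of an $\Aut$-homogeneous Stein manifold on which the roots of such tuples span a tangent space. The $\mathrm{SL}_2$-actions whose standard generators form a compatible tuple were determined in \cite{ADFHK}. Products of flexible varieties with $\C$ and $\C^*$ are treated in \cite{HKR}. All these results are sufficient conditions.

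Our first result is a characterization. We call a Lie algebra $\g$ of vector fields \textit{full} at $x\in X$ if every $2$-jet of a vector field at $x$ is the jet of an element of $\g$.

\begin{thm}\label{thm:char}
A Stein manifold $X$ has the density property if and only if
\begin{enumerate}[label=(\arabic*)]
\item $\Lie$ is full at some point, and
\item the only closed $\Aut$-invariant subalgebras of $\OO(X)$ are $\C$ and $\OO(X)$.
\end{enumerate}
\end{thm}

The next theorem shows that condition (I) alone reduces the problem to finitely many derivatives at one point.

\begin{thm}\label{thm:crit}
Let $X$ be an $\Aut$-homogeneous Stein manifold, and let $B$ be the algebra generated by the kernels of all non-zero complete vector fields. Assume that $\overline B$ contains a non-zero ideal of $\OO(X)$. Then $X$ has the density property if and only if $\Lie$ is full at some point. This is the case if
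\begin{enumerate}[label=(\alph*)]
\item for some $x\in X$, the linear parts of the elements of $\Lie$ vanishing at $x$ act irreducibly on $T_xX$, and
\item $\ker\theta^2\neq\ker\theta$ for one complete vector field $\theta$.
\end{enumerate}
\end{thm}

Homogeneity and (a) are necessary for the density property. By Theorem \ref{thm:char}, so is the assumption on $B$, unless $B=\C$. Thus Theorem \ref{thm:crit} covers every manifold covered by \cite[Theorem 1]{AFHKS}. In place of the tree (II) it asks for one function and one vector field, with no relation between different kernels.

An affine algebraic manifold is \textit{flexible at $x$} if locally nilpotent derivations (LNDs) span $T_xX$, and \textit{flexible} if this holds at all points \cite{AFKKZ}. For such manifolds the condition on jets is automatic.

\begin{thm}\label{thm:flex}
Let $X$ be an affine algebraic manifold which is flexible at some point. Assume that $\C[X]$ is integral over the algebra generated by the kernels of the non-zero complete algebraic vector fields. Then
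\begin{enumerate}[label=(\roman*)]
\item $X$ has the algebraic density property if and only if $\Liealg$ spans every tangent space,
\item $X$ has the density property if and only if it is $\Aut$-homogeneous.
\end{enumerate}
The integrality assumption holds if $\dim X=2$, and also if a reductive group of dimension at least two acts faithfully on $X$.
\end{thm}

In particular, every Gizatullin surface with a transitive group of algebraic automorphisms has the algebraic density property. This was conjectured by Andrist \cite{And}; special cases are in \cite{Don,AKP,And}. For $\mathrm{SL}_2$-actions, the condition on highest weights from \cite{ADFHK} is no longer needed.

One would like to drop the integrality assumption and conclude that every flexible affine manifold has the algebraic density property. This is false, even in the presence of a $\C^*$-action.

\begin{thm}\label{thm:counter}
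There is a flexible affine algebraic manifold of dimension four, with a faithful $\C^*$-action, which does not have the algebraic density property.
\end{thm}

Andrist and Kutzschebauch \cite{AK} showed that their algebraic overshear density property implies flexibility, and proved the converse when there is a compatible pair of LNDs. Our results show that the converse is true for surfaces and false in dimension four. We leave open the case of threefolds. We also do not decide whether our fourfold, or $(\C^*)^n$, has the holomorphic density property.

\bigskip

Section 2 shows that a full Lie algebra is a module over a large algebra of functions. The idea comes from Razmyslov \cite{Raz}, who recovered the regular functions on a smooth affine variety from its vector fields by a multilinear polynomial map. Section 3 contains the proofs of Theorems \ref{thm:char} and \ref{thm:crit}. Theorem \ref{thm:flex} is proved in Section 4, and Theorem \ref{thm:counter} in Section 5.

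\section{Multipliers of Lie algebras of vector fields}
We treat two settings at once. Either $X$ is Stein, $A=\OO(X)$ and $\VF$ is the Lie algebra of holomorphic vector fields, or $X$ is affine, $A=\C[X]$ and $\VF$ consists of the algebraic vector fields.

\begin{defi}
The algebra of multipliers of a Lie subalgebra $\g\subset\VF$ is
\[ R(\g)=\{f\in A: f\g\subset\g\}. \]
\end{defi}

It is stable under $\g$, by the identity
\begin{equation}\label{eq:leibniz}
\theta(f)\,\eta=[\theta,f\eta]-f[\theta,\eta].
\end{equation}

\begin{theorem}\label{thm:mult}
If $\g$ is full at $x$, then the differentials of the functions in $R(\g)$ span $T_x^*X$.
\end{theorem}

The next two lemmas follow Razmyslov's method. We include proofs, since we need this precise form.

\begin{lemma}\label{lem:P}
Let $\s$ be a simple complex Lie algebra with basis $e_1,\dots,e_N$. There are an integer $q\geq1$ and a polynomial $P$ in $N$ non-commuting variables such that $P$ has degree $q$ in each variable, $P$ is invariant under linear substitutions from $\mathrm{SL}_N(\C)$, and
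\[ P(\ad e_1,\dots,\ad e_N)=\id_\s . \]
\end{lemma}

\begin{proof}
For $x=(x_1,\dots,x_N)\in\s^N$ let $\det(x)$ be the determinant with respect to the basis. It suffices to find a polynomial $Q$ and $q\geq 1$ with
\begin{equation}\label{eq:Q}
Q(\ad x_1,\dots,\ad x_N)=\det(x)^q\,\id\qquad\text{for all }x\in\s^N.
\end{equation}
Indeed, we then take the homogeneous part of degree $qN$ and average it over $\mathrm{SU}_N$. The result is multiplied by $\det(g)^q$ under $g\in\mathrm{GL}_N(\C)$, so it has degree $q$ in each variable. A change of basis only rescales (\ref{eq:Q}). We may therefore assume that the $e_a$ lie in a compact real form and are orthonormal for $-\kappa$, where $\kappa$ is the Killing form.

Every linear map of $\End\s$ to itself has the form $Z\mapsto\sum B_\nu ZC_\nu$. Since $\ad$ is injective, each map $z\mapsto e_a^*(z)\,\id$ on $\s$ has the form $\sum B_\nu\ad(z)C_\nu$. Hence $\det(x)\,\id$ is a linear combination of expressions
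\[ \sum_{\sigma\in S_N}\sgn(\sigma)\,B_0\ad(x_{\sigma(1)})B_1\cdots\ad(x_{\sigma(N)})B_N . \]
By Burnside's theorem we can take the $B_i$ to be products of operators $\ad e_a$. Choose a non-zero expression of this kind, and replace the factors $\ad e_a$ in it by $\ad y_1,\dots,\ad y_m$ with independent variables $y_j\in\s$. We obtain a multilinear map $f(x;y)=\det(x)\phi(y)$ with $\phi\neq0$. As $f$ is alternating in $x$,
\begin{equation}\label{eq:trace}
\kappa(z,z')f(x;y)=\sum_{i=1}^N f(x_1,\dots,[z,[z',x_i]],\dots,x_N;y).
\end{equation}
By repeated use of (\ref{eq:trace}), the product of $f(x;y)$ with any polynomial in the $\kappa(x_i,x_j)$ is again a polynomial in the operators $\ad x_i$ and $\ad y_j$.

Let $f'$ be obtained from $f$ by reversing all products. The $\ad e_a$ are skew-Hermitian, so on basis vectors $f'$ is the adjoint of $f$, up to a fixed sign. The operator
\[ Z=\sum_{a_1,\dots,a_m}\phi(e_{a_1},\dots,e_{a_m})\,\phi(e_{a_1},\dots,e_{a_m})^* \]
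is non-zero. It commutes with the adjoint group, because $\phi$ is equivariant and $\sum e_a\otimes e_a$ is invariant. By Schur's lemma it is a scalar. Let $(K^{ij})$ be the adjugate of the matrix $(-\kappa(x_i,x_j))$. Then $\sum K^{ij}x_i\otimes x_j=\det(x)^2\sum e_a\otimes e_a$, and therefore
\[ \sum K^{i_1j_1}\cdots K^{i_mj_m}\,f(x;x_{i_1},\dots,x_{i_m})\,f'(x;x_{j_1},\dots,x_{j_m})=\pm\det(x)^{2m+2}Z. \]
The left side is a polynomial in the $\ad x_i$. This proves (\ref{eq:Q}).
\end{proof}

We apply the lemma to $\s=\mathfrak{sl}_{n+1}$, so that $N=n^2+2n$. As basis we take the vector fields $\partial_i$, $z_j\partial_i$ and $z_j\sum_i z_i\partial_i$ on $\C^n$, with $e_1=\partial_1$.

\begin{lemma}\label{lem:E}
For $\eta=(\eta_1,\dots,\eta_N)\in\VF^N$, the operator $E_\eta=P(\ad\eta_1,\dots,\ad\eta_N)$ on $\VF$ is $A$-linear, and so is an endomorphism of $TX$. Moreover, for $x\in X$:
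\begin{enumerate}[label=(\roman*)]
\item if the $2$-jet of $\eta_1$ at $x$ vanishes, then $E_\eta(x)=0$;
\item if in some chart centred at $x$ each $\eta_a$ has the same $2$-jet as $e_a$, then $E_\eta(x)=\id$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define the weight of a vector field at $x$ to be its order of vanishing minus one. The weight of a bracket is at least the sum of the weights. After a substitution from $\mathrm{SL}_N(\C)$, which does not change $E_\eta$, we can divide the $\eta_a$ into $n$ fields of weight $\geq-1$, $n^2$ fields of weight $\geq0$ and $n$ fields of weight $\geq1$. Each of them occurs $q$ times in every monomial of $P$, so $E_\eta$ does not lower the weight. Thus $(E_\eta\zeta)(x)$ depends only on $\zeta(x)$. This holds at every $x$, which gives $A$-linearity.

In case (i) we can keep $\eta_1$ in the third group, and then $E_\eta$ raises the weight. In case (ii), replacing one factor $\ad\eta_a$ by $\ad(\eta_a-e_a)$ yields an operator which raises the weight. Hence $E_\eta(x)$ is the value at the origin of $P(\ad e_1,\dots,\ad e_N)$, and this operator fixes each $\partial_i$.
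\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Choose a connected neighbourhood $U$ of $x$ at all points of which $\g$ is full. Let $\eta_1\in\g$ be the bracket of two elements with $2$-jets $z_2^2\partial_1$ and $z_1^2\partial_2$ at $x$. Then $\eta_1\neq0$, and its $2$-jet at $x$ vanishes. Near any $y\in U$ with $\eta_1(y)\neq0$ there is a chart in which $\eta_1=\partial_1$. By Lemma \ref{lem:E} we can choose $\eta_2,\dots,\eta_N\in\g$ such that $E_\eta(x)=0$ and $E_\eta(y)=\id$.

Let $\mathcal E$ be the algebra of endomorphisms of $TX$ which map $\g$ to $\g$. It contains $\id$ and $E_\eta$, and its scalar elements form $R(\g)$. We claim that $R(\g)$ contains a non-constant function. If all elements of $\mathcal E$ are scalar, $E_\eta$ provides one.

Otherwise choose $y$ so that, in addition, $\mathcal E(y)\subset\End T_yX$ contains a non-scalar element. For $\theta\in\g$ and $E\in\mathcal E$, the commutator $[\ad\theta,E]$ lies in $\mathcal E$. Taking $\theta(y)=0$, we see that $\mathcal E(y)$ is stable under commutators with all of $\End T_yX$. Hence $\mathcal E(y)=\End T_yX$. By Formanek's theorem \cite{For}, there is a non-commutative polynomial $C$ without constant term whose values on $n\times n$ matrices are scalar and not all zero. For suitable $E_1,\dots,E_l\in\mathcal E$, the scalar $C(E_\eta E_1,\dots,E_\eta E_l)$ vanishes at $x$ but not at $y$. The claim follows.

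Since $\g$ spans $T_xX$, we can differentiate a non-constant $r\in R(\g)$ along elements of $\g$ until its differential at $x$ is non-zero. So the space $d_xR(\g)$ is non-zero. It is invariant under the linear parts of the elements of $\g$ vanishing at $x$, that is, under $\mathfrak{gl}(T_xX)$. Therefore it equals $T_x^*X$.
\end{proof}

\section{First integrals and the density property}
In this section ``closed'' refers to the compact-open topology if $X$ is Stein, and imposes no condition if $X$ is affine. In both settings, a closed ideal of $A$ without common zeros equals $A$.

\begin{lemma}\label{lem:ideal}
\begin{enumerate}[label=(\roman*)]
\item If $L\subset\VF$ is an $A$-submodule which spans $T_xX$, then there is $f\in A$ with $f(x)\neq0$ and $f\,\VF\subset L$. In particular, a closed submodule which spans every tangent space equals $\VF$.
\item Suppose that $\g$ spans every tangent space. If a closed $\g$-stable subspace $V\subset A$ contains a non-zero ideal, then $V=A$.
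\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $\theta_1,\dots,\theta_n\in L$ and an $n$-form $\Omega$ such that $f=\Omega(\theta_1,\dots,\theta_n)$ is non-zero at $x$. By Cramer's rule, $f\eta=\sum_i\Omega(\theta_1,\dots,\eta,\dots,\theta_n)\theta_i$, with $\eta$ in the $i$-th place.

(ii) Let $J$ be the largest ideal in $V$. It is closed. It is also $\g$-stable, since $J+\theta(J)$ is an ideal in $V$ for $\theta\in\g$. Differentiating a non-zero element of $J$ shows that $J$ has no common zero.
\end{proof}

We prove Theorem \ref{thm:char} together with its algebraic version.

\begin{theorem}\label{thm:charalg}
An affine algebraic manifold $X$ has the algebraic density property if and only if $\Liealg$ is full at some point and the only $\Liealg$-stable subalgebras of $\C[X]$ are $\C$ and $\C[X]$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:char} and \ref{thm:charalg}]
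Let $\g$ be $\overline{\Lie}$ or $\Liealg$, respectively. Call a closed subspace of $A$ invariant if it is $\Aut$-invariant, respectively $\g$-stable. In both cases invariant subspaces are $\g$-stable. Note also that $\Lie$ and its closure have the same $2$-jets.

Assume the two conditions. The algebra $R(\g)$ is closed and invariant, and $R(\g)\neq\C$ by Theorem \ref{thm:mult}. Hence $\g$ is an $A$-module. The closed ideal $J=\{f:f\,\VF\subset\g\}$ is non-zero by Lemma \ref{lem:ideal}(i). It is invariant; in the affine case this follows from (\ref{eq:leibniz}). Therefore the closure of $\C+J^2$ equals $A$. At a common zero of $J$ all functions in this closure would have zero differential. So $J=A$, that is, $\g=\VF$.

Conversely, let $\g=\VF$. Then $\g$ is full everywhere. If a closed invariant subalgebra contains a non-constant function $f$, then it contains the non-zero ideal $\{\theta(f):\theta\in\VF\}$. It equals $A$ by Lemma \ref{lem:ideal}(ii).
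\end{proof}

Let $B(\g)$ be the algebra generated by the kernels of all $\theta\in\g\setminus\{0\}$ with $(\ker\theta)\,\theta\subset\g$. Recall that if $\theta$ is complete and $a\in\ker\theta^2$, then $a\theta$ is complete, since $a$ is an affine function of time along each orbit of $\theta$. Such fields $a\theta$ are called \textit{overshears} of $\theta$.

\begin{lemma}\label{lem:conductor}
Suppose that $\g$ is full at some point. For every finitely generated subalgebra $B'\subset B(\g)$ there is a non-zero $s\in R(\g)$ with $sB'\subset R(\g)$.
\end{lemma}

\begin{proof}
We have $B'\subset\mathrm{span}(\prod_{i=1}^m\ker\theta_i)$ for finitely many $\theta_i$ as in the definition of $B(\g)$. By Theorem \ref{thm:mult} there are $r_i\in R(\g)$ with $\theta_i(r_i)\neq0$. For $f\in\ker\theta_i$ the field $f\theta_i$ lies in $\g$, so $f\theta_i(r_i)\in R(\g)$. Take $s=\prod_i\theta_i(r_i)$.
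\end{proof}

\begin{lemma}\label{lem:jets}
Let $\theta^2(a)=0=\theta(f)$, and suppose that $\g$ contains $\theta$, $f\theta$, $a\theta$ and $fa\theta$. Let $x$ be a point with $\theta(a)(x)\neq0$ and $d_xf\neq0$. If the linear parts of the elements of $\g$ vanishing at $x$ act irreducibly on $T_xX$, then $\g$ is full at $x$.
\end{lemma}

\begin{proof}
Let $\g_0$ be the Lie algebra of these linear parts. The values of $\g$ at $x$ form a non-zero $\g_0$-invariant subspace, so they fill $T_xX$. We may assume $a(x)=f(x)=0$. Put $v=\theta_x$ and $\alpha=d_xa$, normalized so that $\alpha(v)=1$, and let $H=\ker\alpha$. The linear part of $a\theta$ is the projection $v\otimes\alpha$. Decomposing $\g_0$ into eigenspaces of $\ad(v\otimes\alpha)$ gives
\[ \g_0=(U\otimes\alpha)\oplus\mathfrak k\oplus(v\otimes U'),\qquad U\subset H,\quad U'\subset H^*, \]
where $\mathfrak k$ preserves $\C v$ and $H$. Both $\C v\oplus U$ and the annihilator of $U'$ in $H$ are $\g_0$-invariant. Hence $U=H$ and $U'=H^*$, which implies $\g_0=\mathfrak{gl}(T_xX)$.

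The space of quadratic vector fields is the sum of two non-isomorphic irreducible $\mathfrak{gl}_n$-modules: the fields of divergence zero, and the multiples of the Euler field. In suitable coordinates the $2$-jet of $fa\theta$ is $z_1z_2\partial_1$, which lies in neither summand. So it generates the whole space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Fullness is necessary by Theorem \ref{thm:char}. Suppose that $\g=\overline{\Lie}$ is full at one point. By homogeneity it is full at all points. The algebra $\overline B$ is $\Aut$-invariant, so $\overline B=\OO(X)$ by Lemma \ref{lem:ideal}(ii). By Lemma \ref{lem:ideal}(i) it remains to show that the closed algebra $R=R(\g)$ equals $\OO(X)$.

Let $K\subset X$ be compact, and suppose that $|r(y)|\leq\|r\|_K$ for all $r\in R$. We claim that $y$ lies in the $\OO(X)$-convex hull of $K$. Take $b\in B$ with $\|b\|_K\leq1$. By Lemma \ref{lem:conductor} there is $s\neq0$ with $sb^j\in R$ for all $j\geq0$. Let $l$ be the order of $s$ at $y$, and choose a composition $\Delta$ of $l$ elements of $\g$ with $\Delta s(y)\neq0$. Then $\Delta(sb^j)\in R$, and the Leibniz rule gives
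\[ |b(y)|^j\,|\Delta s(y)|=|\Delta(sb^j)(y)|\leq\|\Delta(sb^j)\|_K\leq Cj^l\qquad(j\geq1). \]
Thus $|b(y)|\leq1$. Since $B$ is dense, the claim follows. When $K$ is a point, the claim says that $R$ separates points. By Theorem \ref{thm:mult}, $R$ also provides local coordinates everywhere.

Now let $K$ be $\OO(X)$-convex, and let $\Omega\Subset X$ be a neighbourhood of $K$. By the above and compactness, there are $r_1,\dots,r_m\in R$ which define an injective immersion of $\overline\Omega$ and satisfy $\max|r_i|<1$ on $K$ and $\max|r_i|>1$ on $\partial\Omega$. They embed $\{p\in\Omega:\max|r_i(p)|<1\}$ as a closed submanifold of the unit polydisc. By Cartan's extension theorem, every holomorphic function on $X$ is a uniform limit on $K$ of polynomials in the $r_i$. Hence $R=\OO(X)$.

Finally, assume (a) and (b). By homogeneity, (a) holds at every point. Choose $a\in\ker\theta^2\setminus\ker\theta$. There is a non-constant $f\in\ker\theta$: either $\theta(a)$ is one, or $\theta(a)$ is a non-zero constant and the flow of $\theta$ identifies $X$ with $\{a=0\}\times\C$. Lemma \ref{lem:jets} now applies at a general point.
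\end{proof}

\section{Applications}
\subsection{Flexible varieties}
Let $X$ be affine. If $\theta$ is an LND, $a\in\ker\theta^2\setminus\ker\theta$ and $h=\theta(a)$, then the slice theorem \cite{Fre} states that
\begin{equation}\label{eq:slice}
\C[X]_h=(\ker\theta)_h[a].
\end{equation}

\begin{prop}\label{prop:flex}
Let $X$ be flexible at some point, and let $\g$ be a Lie algebra of algebraic vector fields containing all overshears of LNDs. Then $\g$ is full at a general point. If moreover $\C[X]$ is integral over $B(\g)$, then $R(\g)$ contains a non-zero ideal of $\C[X]$.
\end{prop}

\begin{proof}
Choose LNDs $\theta_1,\dots,\theta_n$ which form a basis of $T_xX$ at a general point $x$. By (\ref{eq:slice}), $d_x(\ker\theta_i)$ is the annihilator of $(\theta_i)_x$. So the linear parts of the fields $f\theta_i$, where $f\in\ker\theta_i$ and $f(x)=0$, include all off-diagonal matrix units in this basis. They act irreducibly, and $\g$ is full at $x$ by Lemma \ref{lem:jets}.

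Put $R=R(\g)$ and $\theta=\theta_1$. By Theorem \ref{thm:mult} there is $r\in R$ with $\theta(r)\neq0$. A suitable $a=\theta^j(r)\in R$ lies in $\ker\theta^2\setminus\ker\theta$. For $h=\theta(a)$ and $f\in\ker\theta$ we have $fh=(f\theta)(a)\in R$. Hence $R_h=\C[X]_h$ by (\ref{eq:slice}).

By integrality, $\C[X]=\sum_{i=1}^lB'm_i$ for some finitely generated $B'\subset B(\g)$ and $m_i\in\C[X]$. Choose $k$ with $h^km_i\in R$ for all $i$, and choose $s$ as in Lemma \ref{lem:conductor}. Then $sh^k\,\C[X]\subset R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}, (i) and (ii)]
In both statements necessity is well known. Let $\g=\Liealg$. By Proposition \ref{prop:flex}, $R(\g)$ contains an ideal $J\neq0$. If $\g$ spans every tangent space, Lemma \ref{lem:ideal} gives first $R(\g)=\C[X]$ and then $\g=\VF$. This proves (i).

For (ii), note that $\overline{\Lie}$ contains the $\OO(X)$-module generated by $J\g$, since $\C[X]$ is dense in $\OO(X)$. This module spans the tangent space at a general point. If $X$ is homogeneous, the sum of its translates under $\Aut$ spans every tangent space, and Lemma \ref{lem:ideal}(i) applies.
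\end{proof}

Suppose that $X$ is flexible and that $\C[X]$ is integral over the algebra generated by the kernels of the non-zero LNDs. Then the proof of (i) applies to the Lie algebra generated by the overshears of LNDs, and shows that it equals $\VF$. This is the algebraic overshear density property of \cite{AK}.

The next two subsections prove the last assertion of Theorem \ref{thm:flex}.

\subsection{Reductive group actions}
\begin{lemma}
If a reductive group $G$ with $\dim G\geq2$ acts faithfully on $X$, then $\C[X]$ is spanned by the kernels of non-zero complete algebraic vector fields.
\end{lemma}

\begin{proof}
The group $G$ contains a two-dimensional torus or a subgroup isogenous to $\mathrm{SL}_2$. In the first case, $\C[X]$ is spanned by weight vectors, and each is annihilated by a non-zero element of the Lie algebra of the torus. In the second case, $\C[X]$ is spanned by the translates of highest weight vectors, and each is annihilated by a non-zero LND.
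\end{proof}

\subsection{Gizatullin surfaces}
A smooth Gizatullin surface is a smooth affine surface with two LNDs $\theta_1,\theta_2$ which are linearly independent at some point. It is well known that then $\ker\theta_i=\C[f_i]$, and that the general fibre of $f_i$ is an orbit of $\theta_i$ isomorphic to $\C$; see for instance \cite[Section 5]{AK}.

\begin{lemma}
The morphism $F=(f_1,f_2)\colon X\to\C^2$ is finite.
\end{lemma}

\begin{proof}
Extend $F$ to a morphism $\overline X\to\PP^1\times\PP^1$ on a smooth completion of $X$. Since $X$ is affine, $\overline X\setminus X$ is a connected curve. Let $C$ be one of its components. If $f_1$ is non-constant on $C$, then a general point of $C$ is the point at infinity of a general orbit of $\theta_1$. On this orbit $f_2$ is a non-constant polynomial, so $f_2\equiv\infty$ on $C$. The same holds with the indices exchanged.

Thus $F(C)$ is either disjoint from $\C^2$ or a point of $\C^2$. The first case occurs for some $C$, and then for all $C$ by connectedness. Hence $F\colon X\to\C^2$ is proper, and therefore finite.
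\end{proof}

\begin{cor}
A smooth Gizatullin surface has the density property if and only if it is $\Aut$-homogeneous. If its algebraic automorphisms act transitively, it has the algebraic density property, and even the algebraic overshear density property.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:flex} and the remark after its proof. In the second case $X$ is flexible, because the set of flexible points is invariant under algebraic automorphisms.
\end{proof}

\section{A flexible variety without the algebraic density property}
By Proposition \ref{prop:flex} and Theorem \ref{thm:charalg}, a flexible variety can fail the algebraic density property only if all complete algebraic vector fields preserve a proper subalgebra of $\C[X]$ other than $\C$. In our example this is the non-negative part of a grading.

\subsection{The construction}
Let $c=21$ and fix $q_0\in\PP^2$. Let $P_0$ be a general form of degree $c$ in $x=(x_0,x_1,x_2)$ vanishing at $q_0$. Let $P_1,P_2$ be general forms of degree $c$ vanishing to order two at $q_0$. Then:
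\begin{enumerate}[label=(G\arabic*)]
\item The curve $P_0=0$ is smooth at $q_0$. Outside $q_0$, the curves $P_1=0$ and $P_2=0$ meet transversally in $\nu=c^2-4$ points $q_1,\dots,q_\nu$, and $P_0(q_i)\neq0$ for $i\geq 1$.
\item Every non-trivial linear combination of $P_0,P_1,P_2$ is irreducible.
\item No member of the pencil spanned by $P_1,P_2$ has a point of multiplicity $\geq6$.
\end{enumerate}
Here (G1) follows from the theorems of Bertini and B\'ezout. For (G2) and (G3), note that among all forms of degree $c$ the reducible ones have codimension $c-1$, and those with a point of multiplicity $\geq6$ have codimension at least $19$. We have imposed at most three linear conditions, and our families have at most two parameters.

Let $\ell_i\subset\C^3$ be the line corresponding to $q_i$, and define
\[ Y=\{(x,u,v)\in(\C^3\setminus\ell_0)\times\C^2: P_0(x)+uP_1(x)+vP_2(x)=0\}. \]
The projection of $Y$ to $U=\C^3\setminus\bigcup_{i=0}^\nu\ell_i$ is a principal $(\C,+)$-bundle for the flow of $\xi=P_2\partial_u-P_1\partial_v$. Fibre coordinates are $w=u/P_2$ where $P_2\neq0$, and $-v/P_1$ where $P_1\neq0$. They differ by a function of $x$. Hence $Y$ is smooth, and
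\[ \omega=dx_0\wedge dx_1\wedge dx_2\wedge dw \]
is a nowhere vanishing form on $Y$. Scaling $x$ defines a free $\C^*$-action on $Y$. In the corresponding grading the $x_i$ have degree $1$, the functions $u,v$ have degree $0$, and $w$ has degree $-c$. A vector field has degree $j$ if it raises degrees by $j$. Our example is
\[ X=Y/\mu_3, \]
where $\mu_3\subset\C^*$ is the group of cube roots of unity. The group $\C^*/\mu_3$ acts faithfully on $X$.

\begin{lemma}\label{lem:affine}
The manifolds $Y$ and $X$ are affine, and $X$ is flexible.
\end{lemma}

\begin{proof}
The equation of $Y$ defines a family $\mathcal C\subset\PP^2\times\C^2$ of irreducible curves over $\C^2$. They are all smooth at $q_0$. So $S=\{q_0\}\times\C^2$ is a Cartier divisor on $\mathcal C$, and it is ample on every fibre. As the base is affine, $\mathcal C\setminus S$ is affine. Now $Y$ is a principal $\C^*$-bundle over $\mathcal C\setminus S$, so $Y$ and $X$ are affine.

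For flexibility we use a construction of Gromov and Winkelmann \cite{Win}. Let $p\in Y$ lie over $x\in U$, and let $b\in\C^3$ be a general vector. Choose linear forms $L_i\neq0$ vanishing on $\ell_i$ and $b$, and put $L=\prod L_i$. Then $L(x)\neq0$, and $\{L\neq0\}$ is an affine subset of $U$. The bundle is trivial over this set, so $\C[Y]_L=\C[x]_L[w']$ with $\xi(w')=1$. Replacing $w'$ by its component of degree $-c$, we may assume that it is homogeneous.

Extend the directional derivative $\partial_b$ by $\partial_b(w')=0$. For large $M$, the field $L_0^jL^M\partial_b$ is a homogeneous LND of $\C[Y]$, and we can choose $j\geq0$ so that its degree is divisible by $3$. The degree $c$ of $\xi$ is divisible by $3$ too. These LNDs descend to $X$, and as $b$ varies they span $T_pY$.
\end{proof}

\subsection{Functions of negative degree}
Since $\C^3\setminus U$ has codimension two, $\ker\xi=\C[x]$ and $\C[Y]$ is factorial. The ring $\C(x)[w]$ is the localization of $\C[Y]$ at $\C[x]\setminus\{0\}$.

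\begin{lemma}\label{lem:negative}
Let $g\in\C[Y]$ be non-zero and homogeneous of negative degree. Write $g=h(x)w^d+\cdots$ as a polynomial of degree $d$ in $w$. Then $h$ is a form of degree $e=dc+\deg g$, and
\begin{enumerate}[label=(\roman*)]
\item $d\geq6$ and $e>20d$,
\item $\mult_qh<5d$ for every $q\in\PP^2$,
\item for general $x$, the polynomial $g(x,\cdot)$ has at least two distinct roots.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $d!\,h=\xi^d(g)\in\ker\xi$, so $h$ is a form of degree $e<dc$. We first show that $\mult_{q_i}h\geq d$ for $i\geq1$. Let $O$ be the local ring of $\C^3$ at the generic point of $\ell_i$. Its maximal ideal is $(P_1,P_2)$. Represent $g$ by a polynomial $G\in O[u,v]$ of minimal degree $m$, with top degree form $G_m$. Then $\xi^m(g)=m!\,G_m(P_2,-P_1)$. If this were zero, $G_m$ would be divisible by $uP_1+vP_2$, by Gauss's lemma. We could then lower the degree of $G$ using the equation of $Y$. Hence $m=d$, and $h=G_d(P_2,-P_1)\in(P_1,P_2)^d$.

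(i) Intersecting $h=0$ with a general member of the pencil gives $ec\geq\nu d$. Thus $e\geq d(c-4/c)>20d$. Together with $e\leq dc-1$ this yields $4d\geq c$, so $d\geq6$.

(ii) Let $\Gamma$ be a member of the pencil through $q$. It is irreducible, and it is smooth at $q_1,\dots,q_\nu$. Write $h=\Gamma^mh'$ with $\Gamma\nmid h'$. Then $m<d$, and $\mult_{q_i}h'\geq d-m$ for $i\geq1$. By B\'ezout's theorem,
\[ \mult_qh'+(\nu-1)(d-m)\leq c(e-mc)<c^2(d-m). \]
So $\mult_qh'<5(d-m)$, and (ii) follows from (G3).

(iii) The prime factors of $g$ in $\C[Y]$ are homogeneous, and one of them has negative degree. By (i) its degree in $w$ is at least six. It remains prime in $\C(x)[w]$, so its roots are distinct.
\end{proof}

\subsection{Complete vector fields}
\begin{prop}\label{prop:nocomplete}
No non-zero homogeneous algebraic vector field $\theta$ of degree $-k\leq-3$ on $Y$ is complete.
\end{prop}

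We compare the speed of the flow with a finite measure on $Y$, in the spirit of the equidistribution theory of Carlson and Griffiths \cite{CG}. Nevanlinna theory was used earlier by Anders\'en \cite{An} to show that tori lack the algebraic density property. Let
\[ \sigma=\frac{|x\wedge\theta(x)|}{|x|^2} \]
be the Fubini--Study speed of the projection of $\theta$ to $\PP^2$, and let $|\omega|^2$ be the measure defined by $\omega$.

\begin{lemma}\label{lem:finite}
If $\sigma\not\equiv0$, there are a non-zero form $h(x)$ and $\alpha,\beta>0$ such that
\[ \int_Y\rho\,|\omega|^2<\infty,\qquad\text{where}\quad\rho=\frac{|x|^{2\alpha}|h|^{2\beta}}{1+\sigma^2}. \]
\end{lemma}

\begin{proof}
Choose $i,j$ with $g=x_i\theta(x_j)-x_j\theta(x_i)\neq0$. This function has degree $2-k<0$. Let $h,d,e$ be as in Lemma \ref{lem:negative}, so that $e=dc+2-k$. For general $x$ write $g=h(x)\prod_{j=1}^d(w-w_j)$, and let $\delta(x)=\max|w_i-w_j|>0$. Then $\delta(\tau x)=|\tau|^{-c}\delta(x)$.

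For $1/d<\lambda<1/(d-1)$ we have, with respect to area measure,
\begin{equation}\label{eq:fibre}
\int_\C\prod_{j=1}^d|w-w_j|^{-2\lambda}\leq C_\lambda\,\delta^{2-2\lambda d}.
\end{equation}
To see this, translate and rescale so that $w_1=0$ and $|w_2|=\delta=1$. For $|w|\geq2$ the integrand is at most $|w/2|^{-2\lambda d}$. For $|w|\leq2$, one of $|w-w_1|$ and $|w-w_2|$ is at least $1/2$, so the integrand is at most $4\sum_j|w-w_j|^{-2\lambda(d-1)}$. Both bounds have uniformly bounded integrals over the respective regions.

Since $(1+\sigma^2)^{-1}\leq\sigma^{-2\lambda}\leq|x|^{4\lambda}|g|^{-2\lambda}$, the integral of $\rho$ over the fibre above $x$ is at most $C_\lambda F_\lambda(x)$, where
\[ F_\lambda=|h|^{-2(\lambda-\beta)}\,\delta^{-2(\lambda d-1)}\,|x|^{2\alpha+4\lambda}. \]
This function on $\C^3$ is homogeneous of degree $2(e\beta+\alpha+\lambda k-c)$. Take $\lambda_0$ slightly larger than $1/d$ and $\alpha>0$ small, and define $\beta$ by
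\[ e\beta+\alpha+\lambda_0k=c-3. \]
Then $F_{\lambda_0}$ has degree $-6$. As $\lambda_0\to1/d$ and $\alpha\to0$,
\[ \lambda_0-\beta\;\longrightarrow\;\frac{3+2/d}{e}<\frac4e<\frac1{5d}. \]
In particular $\beta>0$.

By Lemma \ref{lem:negative}(ii) and the Weierstrass preparation theorem, $|h|^{-2/(5d)}$ is locally integrable on $\C^3\setminus\{0\}$. So is $\delta^{-\varepsilon}$ for some $\varepsilon>0$. Indeed, subtract from the $w_j$ their mean. Some elementary symmetric function of the resulting numbers, say of order $l$, is a non-zero rational function of $x$, and its modulus is at most $C\delta^l$.

Choose $\lambda_0$ close enough to $1/d$ and $\alpha$ small enough. By H\"older's inequality, $F_\lambda$ is then locally integrable on $\C^3\setminus\{0\}$ for all $\lambda$ near $\lambda_0$. For $\lambda>\lambda_0$ its degree is greater than $-6$, so it is integrable over $|x|\leq1$. For $\lambda<\lambda_0$ it is integrable over $|x|\geq1$. We use these two bounds on the two regions.
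\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nocomplete}]
Suppose that $\theta$ is complete, with flow $\Phi_t$.

First let $\sigma\equiv0$. Then $\theta$ is tangent to the fibres of $Y\to\PP^2$. A general fibre is $\C^*\times\C$, with coordinates $(\tau,u)$, where $\tau$ scales $x$. If $\theta(u)=0$, then on a general $\C^*$-orbit $\theta$ is a non-zero multiple of $\tau^{1-k}\partial_\tau$, which is not complete. Otherwise Lemma \ref{lem:negative}(iii) shows that on a general fibre $\theta(u)=\tau^{-k}b(u)$, where the polynomial $b\neq 0$ has two distinct roots. The set $b(u)=0$ is invariant under the flow. Along an integral curve outside this set, $u$ is a non-constant entire function omitting two values. This contradicts Picard's theorem.

Now let $\sigma\not\equiv0$, and take $h$ and $\rho$ from Lemma \ref{lem:finite}. Fix a non-empty open set $W\Subset Y\setminus\{h=0\}$. Write $\langle\cdot\rangle_s$ for the mean over $p\in W$, with respect to $|\omega|^2$, and over the circle $|t|=e^s$. Put
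\[ T(s)=\langle\log|x\circ\Phi_t|^2\rangle_s,\qquad S(s)=\langle\sigma^2\circ\Phi_t\rangle_s>0. \]
Define $J_t$ by $\Phi_t^*\omega=J_t\omega$. Since $\Phi_t$ is injective,
\[ \int_W(\rho\circ\Phi_t)|J_t|^2|\omega|^2\leq\int_Y\rho\,|\omega|^2 \]
for every $t$. By Jensen's inequality, $\langle\log(\rho\circ\Phi_t)+\log|J_t|^2\rangle_s$ is bounded above, uniformly in $s$. The function $t\mapsto J_t(p)$ is entire without zeros and $J_0=1$, so $\langle\log|J_t|\rangle_s=0$. By subharmonicity, $\langle\log|h\circ\Phi_t|\rangle_s\geq\inf_W\log|h|$. Using the concavity of the logarithm once more, we obtain
\begin{equation}\label{eq:smt}
\alpha\,T(s)\leq C+\log(1+S(s)).
\end{equation}

On the other hand $\partial_t\partial_{\bar t}\log|x\circ\Phi_t|^2=\sigma^2\circ\Phi_t$, so $T''=4e^{2s}S>0$. As $T$ is bounded for $s\to-\infty$, it is increasing and tends to infinity. By (\ref{eq:smt}), $T''\geq\exp(\alpha T/2)$ for large $s$. Multiplying by $T'$ and integrating gives $T'\geq\exp(\alpha T/5)$ for large $s$. Then the positive function $\exp(-\alpha T/5)$ has derivative at most $-\alpha/5$ on a half-line $[s_0,\infty)$, which is impossible.
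\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
By Lemma \ref{lem:affine}, $X$ is a flexible affine manifold of dimension four. A non-zero complete algebraic vector field on $X$ lifts to a complete field $\theta=\sum_{j\geq m}\theta_j$ on $Y$. Here $\theta_j$ has degree $j$, only multiples of $3$ occur, and $\theta_m\neq0$.

We claim that $\theta_m$ is complete. For $z\in\C^*$, the field $\theta^z=\sum z^{j-m}\theta_j$ is a constant multiple of a translate of $\theta$ under $\C^*$, so it is complete. Also $\theta^0=\theta_m$. Embed $Y$ as a closed subvariety of some $\C^M$, and let $\gamma(t,z)$ be the integral curve of $\theta^z$ starting at a given point. The map $\gamma$ is holomorphic on $\C\times\C^*$, and also on $\{|t|<\varepsilon,\ |z|<2\}$ for some $\varepsilon>0$. Hence
\[ t\longmapsto\frac1{2\pi i}\int_{|z|=1}\gamma(t,z)\,\frac{dz}z \]
is an entire extension of $\gamma(\cdot,0)$. By the identity theorem it lies in $Y$ and is an integral curve of $\theta_m$. This proves the claim.

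Proposition \ref{prop:nocomplete} now gives $m\geq0$. The vector fields without components of negative degree form a Lie algebra, which therefore contains $\Liealg$. But the $x_i$ have no common zero on the affine variety $Y$, so $\sum x_iy_i=1$ for some $y_i\in\C[Y]$ of degree $-1$. If $y_i\neq0$, then $y_i^3\sum_jx_j\partial_{x_j}$ is a non-zero vector field of degree $-3$. It descends to $X$ and does not belong to $\Liealg$.
\end{proof}

\end{document}
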